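\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Translating graphs over a slab]{A convexity theorem for complete\\ translating graphs over a slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete translating graph for the mean curvature flow is convex whenever its domain is a slab of $\R^n$, for every $n\ge2$ and with no hypothesis on curvature or growth. For $n\ge3$, earlier convexity results required pinching or symmetry. We also construct, for every $n\ge3$, a complete translating graph that is not convex. For $n\ge4$ it is contained in a slab.
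\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

This paper deals with the convexity of solutions of the translator equation
\begin{equation}\label{eq}
\dv\Big(\frac{Du}{\sqrt{1+|Du|^2}}\Big)=\frac1{\sqrt{1+|Du|^2}}
\end{equation}
in a domain of $\R^n$, $n\ge2$. The equation says that the graph of $u$ moves under mean curvature flow by vertical translation at unit speed. We call a solution \emph{complete} if its graph is complete for the induced metric. The basic examples are the bowl, which is entire and radial, and the grim reaper cylinder $u=-\log\cos x_1$, which is defined on a slab.

Translating graphs have positive mean curvature, and it is a central question whether the complete ones are convex. Blow-up limits of compact mean convex flows are convex, by the work of Huisken and Sinestrari \cite{HS} and of White \cite{Wh2}, and so are noncollapsed ancient flows \cite{HK}. These results do not apply to translators in a slab, which are collapsed. On the other hand, slabs cannot be avoided: Wang \cite{Wang} proved that a complete convex solution is either entire or defined on a slab, and that both cases occur.

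For $n=2$ the question is settled. Shahriyari \cite{Sha} showed that the domain of a complete solution is the plane, a half-plane or a strip. Spruck and Xiao \cite{SX} then proved that every complete mean convex translator in $\R^3$ is convex. Their theorem is the starting point of the classification of complete translating graphs in $\R^3$ by Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}.

For $n\ge3$, there are many complete solutions on slabs \cite{Wang,HIMW,BLT,BLT2}, but convexity has been obtained only under additional hypotheses. Bourni, Langford and Tinaglia \cite{BLT} proved it for translators with suitable symmetries. Spruck and Sun \cite{SpS} proved it for uniformly $2$-convex translators, and Xie and Yu \cite{XY} for $2$-convex ones. We know of no result for general solutions on a slab in any dimension $n\ge3$.

Our approach has a parallel in a different subject. Chen, Lin and Zou \cite{CLZ} proved Liouville theorems for Lane-Emden problems in a half-space by showing that solutions are convex in the normal direction. Their tool is the quotient of a second derivative by a positive solution of the linearized equation. Dupaigne, Sirakov and Souplet \cite{DSS} extended the method to unbounded solutions. Li and Souplet \cite{LS} treated unbounded solutions of the Lane-Emden system, by first proving that the quotient is bounded on each finite strip. As in \cite{LS}, we first bound a quotient of this kind.

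\subsection{Main results}

We write $x=(x_1,x')\in\R\times\R^{n-1}$ and, for $b>0$,
$$\Omega=(-b,b)\times\R^{n-1}.$$
The two components of $\partial\Omega$ will be called the walls.

\begin{theorem}\label{thm1}
Let $n\ge2$. Every complete solution $u\in C^2(\Omega)$ of \eqref{eq} is convex.
\end{theorem}

Nothing is assumed about the curvature of the graph, the growth of $u$ as $|x'|\to\infty$, or the sign of $u$ near the walls. The proof also gives the following information, which for $n=2$ is contained in \cite{SX,HIMW}. Related results in higher dimensions, under convexity, symmetry or asymptotic hypotheses, are in \cite{Wang,BLT,BLT2,GM}.

\begin{theorem}\label{thm2}
Let $u$ be as in Theorem \ref{thm1}. Then $b\ge\pi/2$, $u$ is even in $x_1$, and
$$\sup_\Omega|D_{x'}u|=\sqrt{(2b/\pi)^2-1}.$$
In particular, if $b=\pi/2$, then $u=-\log\cos x_1$ up to an additive constant.
\end{theorem}

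In contrast with the case $n=2$, some hypothesis on the domain is necessary. For $n\ge3$ and $a>0$ set
$$\gamma(r)=\int_1^r\frac{ds}{\sqrt{s^{2n-4}-1}},\qquad
\cO_a=\big\{x\in\R^n:\ |x'|>a,\ |x_1|<a\gamma(|x'|/a)\big\}.$$
The boundary $\cC_a$ of $\cO_a$ is the catenoid with neck radius $a$.

\begin{theorem}\label{thm3}
Let $n\ge3$. For all large $a$, equation \eqref{eq} has a complete solution on $\cO_a$. Its Hessian has a negative eigenvalue at some point.
\end{theorem}

Thus the theorem of Spruck and Xiao does not extend to $\R^{n+1}$ for any $n\ge3$. Moreover $\gamma$ is bounded for $n\ge4$, so in Theorem \ref{thm1} it is not enough that the domain be \emph{contained} in a slab. We do not treat entire graphs or graphs over a half-space.

\subsection{Plan of the proof}

Points of $\R^{n+1}$ are written $X=(x_1,x',z)$, and $e=e_{n+1}$. Let $\Sigma$ be the graph of $u$, $\nu$ its upward unit normal and $A$ its second fundamental form. Equation \eqref{eq} states that the mean curvature is
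$$H=\nu\cdot e=(1+|Du|^2)^{-1/2}.$$
Any oriented hypersurface with $H=\nu\cdot e$ is called a translator. We denote by $\kappa_1\le\dots\le\kappa_n$ the principal curvatures, and we set
$$\eta=\kappa_1/H\quad\text{wherever }H>0.$$
Theorem \ref{thm1} results from four statements, in all of which $u$ is a complete solution on $\Omega$.

\begin{proposition}\label{propA}
The function $u$ tends to $+\infty$ at every point of $\partial\Omega$. For any sequence of vectors $Q_k\perp e_1$, a subsequence of $\Sigma-Q_k$ converges locally smoothly, with multiplicity one, to a properly embedded translator with $H\ge0$, which may be empty or disconnected.
\end{proposition}

\begin{proposition}\label{propB}
There is $c_0>0$ such that $H\ge c_0(b-|x_1|)$ on $\Sigma$.
\end{proposition}

\begin{proposition}\label{propC}
The quotient $|A|/H$ is bounded on $\Sigma$. Moreover, if $P_k\in\Sigma$ and $H(P_k)\to0$, then $\liminf_k\eta(P_k)\ge0$.
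\end{proposition}

\begin{proposition}\label{propD}
The conclusions of Propositions \ref{propA} and \ref{propC} imply that $\eta\ge0$ on $\Sigma$.
\end{proposition}

The function $H$ is the positive solution of the linearized equation generated by vertical translations. Hence $\eta$ plays the role of the quotient $u_{x_nx_n}/u_{x_n}$ of \cite{CLZ,DSS,LS}. The quotient $A/H$ is itself classical in mean curvature flow (see \cite{Hui,Wh2}), and limits at infinity of a curvature quotient are also used in \cite{SX}. The difficulty is that $H$ is not bounded away from zero, so that $\eta$ could a priori be unbounded.

Our way of resolving this resembles arguments in \cite{LS}. One compares the denominator with another positive function for which Harnack's inequality controls the numerator, and one compensates for the noncompactness of the strip by a tangential perturbation. Here the second function is the distance to a wall. The geometric setting requires the following further ingredients.

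\begin{itemize}
\item Curvature estimates for stable hypersurfaces fail in high dimensions. We obtain Proposition \ref{propA} from the fact that the epigraph of $u$ is outward minimizing, a property exploited by White \cite{Wh1} for mean convex flows, together with the sheeting theorem of Schoen and Simon \cite{SS}. This is where we use that the domain is the whole slab.
\item A calibration bounds the Gaussian area of $\Sigma$ at large scales by $2$. With Huisken's monotonicity formula, this shows that $\Sigma$ consists of just two almost vertical sheets above a Lipschitz graph.
\item On these sheets, a parabolic H\"older estimate and a tangentially perturbed maximum principle give Proposition \ref{propB}. Proposition \ref{propC} then follows by linearization.
\end{itemize}

The examples of Theorem \ref{thm3} are suggested by the eternal flows out of the catenoid of Mramor and Payne \cite{MP}, and by Ilmanen's elliptic regularization \cite{Ilm}.

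Section 2 collects properties of the auxiliary quotients, and Section 3 derives Proposition \ref{propD} from them. Proposition \ref{propA} is proved in Section 4, and Propositions \ref{propB} and \ref{propC} in Section 5. The three theorems are proved in Sections 6 and 7.

\section{Auxiliary functions}

On a translator, let $\cL=\Delta+\nabla_{e^\top}$, where $e^\top$ is the tangential part of $e$. We use the standard identities (see e.g.\ \cite{MSS})
\begin{gather}
\cL x_i=0\quad(1\le i\le n),\qquad \cL z=1,\label{id1}\\
\cL H+|A|^2H=0,\qquad \cL A+|A|^2A=0.\label{id2}
\end{gather}
By the strong maximum principle, a connected translator with $H\ge0$ has $H>0$ or $H\equiv0$. The next lemma is a known consequence of Hamilton's strong maximum principle for tensors \cite{Ham}. We include the proof.

\begin{lemma}\label{lemSMP}
On a connected translator with $H>0$, the function $\eta$ cannot attain a negative minimum.
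\end{lemma}

\begin{proof}
Suppose that $\min\eta=-\sigma<0$, and let $g$ be the metric. The tensor $S=A+\sigma Hg$ is nonnegative and satisfies $\cL S=-|A|^2S$. Let $\mu\ge0$ be its least eigenvalue. Extending a unit eigenvector by parallel transport along radial geodesics, we see that $\cL\mu\le0$ in the viscosity sense. Since $\mu$ vanishes somewhere, $\mu\equiv0$.

On the open set where $S$ has maximal rank, $\ker S$ is therefore a nontrivial smooth subbundle. Let $v$ be a local unit section of it. Then $(\nabla_iS)v=-S\nabla_iv$, hence $(\nabla_iS)(v,v)=0$. Differentiating again, we get
$$2\sum_iS(\nabla_iv,\nabla_iv)=(\Delta S)(v,v)=(\cL S)(v,v)=0.$$
So $\ker S$ is parallel, and the sectional curvature of the plane spanned by $v$ and any $w\perp\ker S$ is zero. Take for $w$ a principal direction for $\kappa_n>0$. By the Gauss equation, that sectional curvature equals $-\sigma H\kappa_n\ne0$, a contradiction.
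\end{proof}

We also need the linear counterpart of Theorem \ref{thm1}, which is well known. Below, $y=(x',z)\in\R^n$.

\begin{lemma}\label{lemLin}
Every positive solution of $\Delta h+h_z=0$ in $\R^n$ is convex.
\end{lemma}

\begin{proof}
Fix a unit vector $\xi$. By the Harnack and Schauder estimates, $h_{\xi\xi}/h$ is bounded. Suppose that its infimum is $-\sigma<0$, and let $y_k$ be a minimizing sequence. A subsequence of $h(y_k+\cdot)/h(y_k)$ converges to a positive solution $\hat h$. The function $\hat h_{\xi\xi}+\sigma\hat h$ is a nonnegative solution that vanishes at $0$, so it is identically zero. Then $\hat h$ changes sign on lines parallel to $\xi$, which is absurd.
\end{proof}

\section{Convexity: proof of Proposition \ref{propD}}

Suppose that $\inf_\Sigma\eta=-\sigma<0$. By Proposition \ref{propC}, $\sigma$ is finite, and a minimizing sequence $P_k=(x_{1,k},x_k',z_k)$ satisfies $\liminf_k H(P_k)>0$. Put
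\begin{equation}\label{Qk}
Q_k=(0,x_k',z_k).
\end{equation}
By Proposition \ref{propA}, along a subsequence, $P_k-Q_k\to P$ and $\Sigma-Q_k$ converges smoothly to a translator. Let $\Gamma$ be the component of the limit through $P$. Since $H(P)>0$, we have $H>0$ on $\Gamma$. Moreover $\eta\ge-\sigma$ on $\Gamma$, with equality at $P$. This contradicts Lemma \ref{lemSMP}.\qed

\section{Limits of translates: proof of Proposition \ref{propA}}

We extend $\nu$ and $H$ to $\Omega\times\R$ as functions independent of $z$. By \eqref{eq}, the resulting vector field $Y$ satisfies
\begin{equation}\label{calib}
|Y|=1,\qquad \dv Y=-H\in[-1,0).
\end{equation}

\subsection{Gaussian area and boundary values}

For $Q\in\R^{n+1}$ and $\tau>0$, let
$$\Phi_{Q,\tau}(X)=(4\pi\tau)^{-n/2}e^{-|X-Q|^2/(4\tau)}.$$

\begin{lemma}\label{lemHui}
Let $\Gamma\neq\emptyset$ be a properly embedded translator such that $\cH^n(\Gamma\cap B_r)\le Cr^n$ for all balls of radius $r\ge1$. Then
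$$\lambda(\Gamma):=\lim_{\tau\to\infty}\int_\Gamma\Phi_{\tau e,\tau}$$
exists and $\lambda(\Gamma)\ge1$. If $\lambda(\Gamma)=1$, then $H\equiv0$ on $\Gamma$.
\end{lemma}

\begin{proof}
Fix $P\in\Gamma$ and let $\Theta(\tau)=\int_\Gamma\Phi_{P+\tau e,\tau}$. Then $\Theta(0^+)=1$. Huisken's monotonicity formula \cite{Hui,Eck}, applied to the flow $\Gamma+te$, reads
$$\Theta'(\tau)=\int_\Gamma\Big(\frac H2+\frac{(X-P)\cdot\nu}{2\tau}\Big)^2\Phi_{P+\tau e,\tau}.$$
By the area bound, moving the center from $P+\tau e$ to $\tau e$ changes $\Theta(\tau)$ by $O(\tau^{-1/2})$. Hence $\lambda(\Gamma)=\Theta(\infty)\ge1$. If equality holds, the integrand vanishes for all $\tau$, so $H\equiv0$.
\end{proof}

\begin{lemma}\label{lemGauss}
For all $Q$ and $\tau$, we have
\begin{equation}\label{gauss}
\int_\Sigma\Phi_{Q,\tau}\le2+C(n)b\,\tau^{-1/2}.
\end{equation}
If $u$ tends to $-\infty$ at every point of one wall, then $2$ can be replaced by $1$.
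\end{lemma}

\begin{proof}
Write $\Phi=\Phi_{Q,\tau}$ and let $b'<b$. Apply the divergence theorem to $\Phi Y$ on $\{|x_1|<b',\ z<u(x)\}$, using a cut-off at infinity. By \eqref{calib},
$$\int_{\Sigma\cap\{|x_1|<b'\}}\Phi\le\int_{\Omega\times\R}|\nabla\Phi|\,dX+\sum_\pm\int_{\{x_1=\pm b',\ z<u(x)\}}\Phi .$$
The first term on the right is at most $C(n)b\,\tau^{-1/2}$. Each term of the sum is at most $1$, and it tends to $0$ as $b'\to b$ if $u\to-\infty$ on the corresponding wall.
\end{proof}

Taking $\tau=r^2$ in \eqref{gauss}, we obtain
\begin{equation}\label{area}
\cH^n(\Sigma\cap B_r)\le Cr^n\quad\text{for all balls of radius }r\ge1.
\end{equation}

\begin{lemma}\label{lemBdry}
The function $u$ tends to $+\infty$ at every point of $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $V(r)$ be the area of the intrinsic ball of radius $r$ about $P\in\Sigma$. Integrating $\Delta|X-P|^2\ge2n-2|X-P|$ over this ball gives $(n-r)V\le rV'$. Hence $V(1)\ge c(n)>0$.

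Suppose that $u$ stays bounded along a sequence converging to a point of $\partial\Omega$. By completeness, the corresponding points of $\Sigma$ leave every intrinsic ball. So a bounded subset of $\R^{n+1}$ contains infinitely many disjoint intrinsic unit balls, contradicting \eqref{area}.

Thus $|u|\to\infty$ at $\partial\Omega$, and $\Sigma$ is properly embedded. By connectedness, the sign of the limit is constant on each wall. If it were negative on one wall, Lemma \ref{lemGauss} would give $\lambda(\Sigma)\le1$. This is impossible by Lemma \ref{lemHui}, since $H>0$.
\end{proof}

\subsection{A minimizing property}

Let $E=\{(x,z):x\in\Omega,\ z>u(x)\}$.

\begin{lemma}\label{lemMin}
If $B$ is a ball and $G$ is a set of locally finite perimeter with $E\triangle G\Subset B$, then
\begin{equation}\label{min}
\Per(E;B)\le\Per(G;B)+|E\setminus G|.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lemBdry}, $E\cap B\subset\{|x_1|<b'\}$ for some $b'<b$. Remove from $G$ the set $G\cap B\cap\{|x_1|\ge b'\}$. This leaves $E\setminus G$ unchanged, and it does not increase $\Per(G;B)$ because a slab is convex. So we may assume that $\chi=1_E-1_G$ has compact support in $\Omega\times\R$. Since $Y$ is the inner normal of $E$ along $\Sigma$, \eqref{calib} gives
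$$\Per(E;B)-\Per(G;B)\le\int Y\cdot D\chi=\int H\chi\,dX\le|E\setminus G|.\qedhere$$
\end{proof}

Let $\cK$ be the closure in $L^1_{\rm loc}$ of the family $\{E-Q:\ Q\perp e_1\}$. By \eqref{min}, these sets are almost minimizers of perimeter with uniform constants. For $F\in\cK$, we let $\partial F$ be the support of the perimeter measure, and we take $F$ open. The theory of almost minimizers \cite[Chapters 21, 26, 28]{Mag} gives the following facts.

\begin{itemize}
\item[(a)] $\cK$ is compact, and convergence in $\cK$ implies local Hausdorff convergence of the boundaries. Every $F\in\cK$ satisfies \eqref{min}, and $\partial F$ satisfies \eqref{gauss} and \eqref{area}.
\item[(b)] $|F\cap B_1(P)|\ge c(n)>0$ for every $P\in\partial F$.
\item[(c)] $\partial F$ is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $n-7$. Near a regular point of a limit, the approximating boundaries are single graphs with uniform $C^{1,\alpha}$ bounds. By Schauder estimates they converge smoothly, so the regular part of $\partial F$ is a translator with $H\ge0$.
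\item[(d)] If $\partial F$ lies, near $P\in\partial F$, on one side of a hyperplane through $P$, then $P$ is regular. Indeed, a minimizing cone contained in a half-space is a half-space \cite[Theorem 15.5]{Giu}.
\end{itemize}

Every $F\in\cK$ lies in $\Omega\times\R$ and satisfies $F+se\subset F$ for $s\ge0$. Therefore the monotone limits
$$F^\uparrow=\lim_{s\to\infty}(F-se),\qquad F^\downarrow=\lim_{s\to\infty}(F+se)$$
exist, belong to $\cK$, are invariant under vertical translations, and satisfy $F^\downarrow\subset F\subset F^\uparrow$.

\subsection{Smoothness of the limits}

We use the sheeting theorem \cite[Theorem 1]{SS} in the following form. For each $\Lambda>0$ there are $\delta,C>0$ with this property. Let $M\subset\R^{n+1}$ be an embedded stable minimal hypersurface with $\cH^{n-2}(\overline M\setminus M)=0$, and let $P\in\overline M$. If $\cH^n(M\cap B_R(P))\le\Lambda R^n$ and $|x_1-x_1(P)|\le\delta R$ on $M\cap B_R(P)$, then $\overline M$ is smooth near $P$ and $|A|(P)\le C/R$.

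\begin{lemma}\label{lemCyl}
If $F\in\cK$ is invariant under vertical translations, then $\partial F$ is a finite, possibly empty, union of hyperplanes $\{x_1={\rm const}\}$.
\end{lemma}

\begin{proof}
The regular part $M$ of $\partial F$ has $H=\nu\cdot e=0$. By \eqref{min}, compactly supported outward variations do not decrease its area. Hence
$$\int_M\big(|\nabla\psi|^2-|A|^2\psi^2\big)\ge0$$
for all nonnegative $\psi\in C_c^\infty(M)$. Passing to $|\psi|$, we get the same for all $\psi$, so $M$ is stable. Since $|x_1|\le b$ on $M$, we may apply the sheeting theorem, by (c) and \eqref{area}, at any point and for all large $R$. Thus $\partial F$ is smooth and $A\equiv0$. Its components are hyperplanes contained in the closed slab, and there are finitely many of them by \eqref{area}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
In view of Lemma \ref{lemBdry}, (a) and (c), it remains to show that every $P=(x_0,z_0)\in\partial F$ is regular, for any $F\in\cK$.

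Suppose first that $P\in\partial F^\uparrow\cup\partial F^\downarrow$. By Lemma \ref{lemCyl}, near $P$ the set $F$ either is contained in, or contains, a half-space with $P$ on its boundary. So $P$ is regular by (d).

Otherwise $P\in F^\uparrow\setminus\overline{F^\downarrow}$, and there is a closed ball $B\subset\R^n$ centered at $x_0$ with $B\times\R\subset F^\uparrow\setminus\overline{F^\downarrow}$. By (a), for some large $s$, the set $B\times\{s\}$ lies in $F$ and $B\times\{-s\}$ is disjoint from $\overline F$. The same then holds for the translates $E-Q_k$ converging to $F$, when $k$ is large. So the corresponding translates $u_k$ of $u$ satisfy $|u_k|\le s$ on $B$. The interior gradient estimate for graphical mean curvature flow \cite{CM}, applied to $u_k(x)+t$, bounds $Du_k$ near $x_0$. By elliptic regularity, $\partial F$ is a smooth graph near $P$.
\end{proof}

Arguing by contradiction, we deduce from Proposition \ref{propA} that
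\begin{equation}\label{curv}
\sup_\Sigma|A|<\infty.
\end{equation}

\section{Bound for the quotient: proof of Propositions \ref{propB} and \ref{propC}}

\subsection{The region where $H$ is small}

Set
$$\phi(x')=\min_{|x_1|<b}u(x_1,x'),\qquad \ell(X)=z-\phi(x').$$
By Lemma \ref{lemBdry}, $\phi$ is well defined and continuous, and $\ell\ge0$ on $\Sigma$. We write $\nu_1=\nu\cdot e_1$.

\begin{lemma}\label{lemTip}
{\rm(i)} There is $\eps_0>0$ such that $|\nu_1|\ge1/2$ at every point of $\Sigma$ where $H\le\eps_0$.

{\rm(ii)} The function $\phi$ is Lipschitz with constant $K=1/\eps_0$.

{\rm(iii)} For $P_k\in\Sigma$, we have $H(P_k)\to0$ if and only if $\ell(P_k)\to\infty$.
\end{lemma}

\begin{proof}
Given $P_k\in\Sigma$, define $Q_k$ by \eqref{Qk}. It suffices to argue along subsequences, so we assume that $E-Q_k\to F$ and $P_k-Q_k\to P\in\partial F$.

(i) Suppose that $H(P_k)\to0$. The component $\Gamma$ of $\partial F$ through $P$ has $\nu\cdot e=H\equiv0$, so it is invariant under vertical translations. Hence $\Gamma\subset\partial F^\uparrow$, and $\Gamma$ is a hyperplane $\{x_1={\rm const}\}$ by Lemma \ref{lemCyl}. Therefore $|\nu_1(P_k)|\to1$, which proves (i).

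(ii) At a point where the minimum defining $\phi(x')$ is attained, we have $\nu_1=0$. So $H>\eps_0$ and $|Du|\le K$ there. Thus the continuous function $\phi$ is touched from above, at every point, by a smooth function whose gradient has norm at most $K$ at that point. This gives (ii).

(iii) If $\ell(P_k)\le L$ for all $k$, then (ii) shows that $\partial F\subset\{z\ge-L-K|x'|\}$. So $\partial F$ contains no vertical hyperplane, and $H(P_k)\not\to0$ by the proof of (i).

Conversely, let $\ell(P_k)\to\infty$. Choose $R_k=(\xi_k,x_k',\phi(x_k'))\in\Sigma$, and assume that $\xi_k\to\xi$. By (b), and since $E+se\subset E$, we have $|E\cap B_1(R_k+se)|\ge c(n)$ for all $s\ge0$. It follows that
$$|F\cap B_1((\xi,0,s))|\ge c(n)\quad\text{for all }s\in\R.$$
Hence $F^\downarrow\ne\emptyset$, and by Lemma \ref{lemCyl} the set $F$ contains a slab $\{\alpha<x_1<\beta\}$. This slab separates $\partial F$ into two nonempty, properly embedded translators $\Gamma^-$ and $\Gamma^+$. By \eqref{gauss},
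$$\lambda(\Gamma^-)+\lambda(\Gamma^+)\le2.$$
Lemma \ref{lemHui} now shows that $H\equiv0$ on $\partial F$. Thus $H(P_k)\to0$.
\end{proof}

By Lemma \ref{lemTip}, we can fix $L>0$ and then $c_1>0$ such that
\begin{equation}\label{split}
|\nu_1|\ge\tfrac12\ \text{ on }\Sigma\cap\{\ell\ge L\},\qquad H\ge c_1\ \text{ on }\Sigma\cap\{\ell\le L\}.
\end{equation}
For fixed $x'$, the function $u(\cdot,x')$ tends to $+\infty$ at $\pm b$ and has no critical value in $[\phi(x')+L,\infty)$. It therefore takes each value in this interval exactly twice. Consequently $\Sigma\cap\{\ell\ge L\}$ consists of two graphs over the closure of
$$U=\{y=(x',z)\in\R^n:\ z>\phi(x')+L\}.$$
The two are treated in the same way, so we consider only the left one. We write it as $x_1=-b+h(y)$. Then
$$0<h<2b,\qquad |Dh|\le\sqrt3,\qquad \lim_{z\to\infty}h(0,z)=0.$$
In the coordinates $y$, we have $A_{ij}=h_{ij}/\sqrt{1+|Dh|^2}$. By \eqref{id1}, we also have
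\begin{equation}\label{eqh}
\cL=g^{ij}\partial_{ij}+\partial_z,\qquad g^{ij}=\delta_{ij}-\frac{h_ih_j}{1+|Dh|^2},\qquad \cL h=0.
\end{equation}
The coefficients $g^{ij}$ are uniformly elliptic, and they are bounded in $C^1$ by \eqref{curv}.

\subsection{Proof of Proposition \ref{propB}}\

{\bf Step 1.} {\it Decay of $h$ in a large region.} We claim that
\begin{equation}\label{delta}
\delta(Z):=\sup_{|x'|\le Z^{3/4}}h(x',Z)\to0\quad\text{as }Z\to\infty.
\end{equation}
Let $y_0=(0,Z)$ and $R=Z/(2K+2)$. For large $Z$, Lemma \ref{lemTip}(ii) gives $B_R(y_0)\subset U$. Since $U$ is stable under upward translations, the function $\tilde h(y,t)=h(x',z-t)$ is defined on $B_R(y_0)\times(-R^2,0]$. By \eqref{eqh}, it solves the uniformly parabolic equation
$$\tilde h_t=g^{ij}(x',z-t)\,\tilde h_{ij}.$$
The Krylov--Safonov estimate \cite{KS} provides $C,\alpha>0$, independent of $Z$, such that
$$|h(y)-h(y_0)|\le C\big(|y-y_0|/R\big)^\alpha\quad\text{for }|y-y_0|\le R/2.$$
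Hence $\delta(Z)\le h(0,Z)+CZ^{-\alpha/4}$, and \eqref{delta} follows.

{\bf Step 2.} {\it Comparison of $H$ and $h$.} Let $c_0=c_1/(2b)$ and $w=c_0h-H$. By \eqref{id2}, \eqref{split} and \eqref{eqh},
$$\cL w=|A|^2H\ge0\ \text{ in }U,\qquad w\le c_1\ \text{ in }U,\qquad w\le0\ \text{ on }\partial U.$$
For large $Z$, we introduce on $U_Z=U\cap\{z<Z\}$ the perturbation
$$\theta=c_0\delta(Z)+c_1Z^{-3/2}\big(|x'|^2+2n(Z-z)\big)\ge0.$$
Since $\cL|x'|^2\le2(n-1)$ and $\cL z=1$, we have $\cL\theta<0$. Also $w-\theta\to-\infty$ as $|y|\to\infty$ in $U_Z$.

Next, $w\le\theta$ on $\partial U_Z$. This is clear on $\partial U$. On $\{z=Z\}$, we have $w\le c_0\delta(Z)\le\theta$ if $|x'|\le Z^{3/4}$, and $w\le c_1\le\theta$ otherwise.

The maximum principle gives $w\le\theta$ in $U_Z$. Letting $Z\to\infty$ at a fixed point and using \eqref{delta}, we obtain
\begin{equation}\label{Hh}
H\ge c_0h\quad\text{in }U.
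\end{equation}
Together with the analogous bound on the right sheet and \eqref{split}, this proves the proposition.\qed

\subsection{Proof of Proposition \ref{propC}}

Let $H(P_k)\to0$. Then $\ell(P_k)\to\infty$ by Lemma \ref{lemTip}. Along a subsequence, we may assume that $P_k=(-b+h(y_k),y_k)$ lies on the left sheet. Since $\phi$ is Lipschitz, ${\rm dist}(y_k,\partial U)\to\infty$. By \eqref{Hh}, $h(y_k)\to0$.

Apply the Harnack and Schauder estimates to the linear equation \eqref{eqh}. They show that a subsequence of $h(y_k+\cdot)/h(y_k)$ converges in $C^2_{\rm loc}(\R^n)$ to a positive function $\hat h$. In particular $Dh(y_k+\cdot)\to0$ locally uniformly, so that $\Delta\hat h+\hat h_z=0$ and
$$A_{ij}(P_k)/h(y_k)\to\hat h_{ij}(0).$$
The matrix $D^2\hat h(0)$ is nonnegative by Lemma \ref{lemLin}, while $H(P_k)/h(y_k)\ge c_0$ by \eqref{Hh}. Along this subsequence, $(|A|/H)(P_k)$ is therefore bounded and $\liminf_k\eta(P_k)\ge0$.

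This applies to a subsequence of any sequence along which $H\to0$. In view of \eqref{curv}, both assertions follow.\qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Propositions \ref{propA}--\ref{propD} give $A\ge0$, that is, $D^2u\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\bf Step 1.} {\it Uniform estimates.} We first show that
\begin{equation}\label{unif}
u(x_1,x')-\phi(x')\to\infty\quad\text{as }|x_1|\to b,\text{ uniformly in }x'.
\end{equation}
Let $P_k\in\Sigma$ with $|x_1(P_k)|\to b$. Any limit of $\Sigma-Q_k$ touches $\partial\Omega\times\R$ from inside. By \eqref{id1} and the strong maximum principle, it contains the hyperplane that it touches. So $H(P_k)\to0$, and $\ell(P_k)\to\infty$ by Lemma \ref{lemTip}. This proves \eqref{unif}.

By Proposition \ref{propB}, $Du$ is bounded on $\{|x_1|\le b'\}$ for each $b'<b$. By \eqref{unif}, the minimum defining $\phi$ is attained in a fixed slab of this type. Hence $u-\phi$ is bounded on each of these slabs. It follows that any sequence
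\begin{equation}\label{transl}
u(x_1,x'+x_k')-\phi(x_k')
\end{equation}
has a subsequence converging in $C^2_{\rm loc}(\Omega)$ to a solution $u_\infty$, which tends to $+\infty$ on $\partial\Omega$.

{\bf Step 2.} {\it Symmetry.} We use Alexandrov reflection, as in \cite{SX}. For $0<t<b$, let
$$w(x)=u(2t-x_1,x')-u(x_1,x'),\qquad t\le x_1<b.$$
By Step 1, $w$ is bounded above and tends to $-\infty$ uniformly as $x_1\to b$. Suppose that $\sup w>0$, and use a maximizing sequence in \eqref{transl}. The function $w_\infty$ associated with $u_\infty$ vanishes on $\{x_1=t\}$ and has a positive interior maximum. This contradicts the strong maximum principle, because $w_\infty$ is the difference of two solutions of \eqref{eq}. Thus $w\le0$. Letting $t\to0$, and then exchanging the two walls, we find that $u$ is even in $x_1$.

{\bf Step 3.} {\it The slope.} Let $\xi\perp e_1$ be a unit vector of $\R^n$. The function $t\mapsto u(x+t\xi)$ is convex and differs from $\phi(t\xi)$ by a bounded function. Therefore
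$$\lim_{t\to\infty}u_\xi(x+t\xi)=\sup_\Omega u_\xi\le K\quad\text{for every }x\in\Omega.$$
So $s:=\sup_\Omega|D_{x'}u|$ is finite, and we can choose $\xi$ with $\sup_\Omega u_\xi=s$. Take $x_k'=k\xi$ in \eqref{transl}. The limit satisfies $\partial_\xi u_\infty\equiv s$ and $|D_{x'}u_\infty|\le s$. Hence $u_\infty=f(x_1)+s\,\xi\cdot x$ for some function $f$.

With $m=\sqrt{1+s^2}$, equation \eqref{eq} becomes $f''=1+(f')^2/m^2$. The maximal solutions of this equation are defined on intervals of length $\pi m$. Since $f$ blows up at $\pm b$, we get $2b=\pi\sqrt{1+s^2}$. The remaining assertions follow.
\end{proof}

\section{Nonconvex translators: proof of Theorem \ref{thm3}}

In this section, ``invariant'' refers to the action of $SO(n-1)$ on $x'$, and $r=|x'|$.

{\bf Step 1.} {\it A supersolution.} Let $d$ be the distance to $\cC_a$. Since $\cC_a=a\,\cC_1$, the function $d$ is smooth on $\cO_a\cap\{d\le4\}$ when $a$ is large. The principal curvatures $k_i$ of $\cC_a$ are $O(1/a)$ and have sum zero. So on this set
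$$|\Delta d|=\Big|\sum_i\frac{k_i}{1-dk_i}\Big|=d\sum_i\frac{k_i^2}{1-dk_i}\le\frac{C(n)\,d}{a^2}.$$
Fix a smooth function $\vartheta$ on $[0,\infty)$ with $0\le\vartheta'\le1/2$, $\vartheta(t)=t/2$ near $0$, and $\vartheta(t)=\pi/2$ for $t\ge3.5$. Set
$$\bar u=\int_d^\infty\cot\vartheta(t)\,dt.$$
Then $\bar u\ge0$ is smooth in $\cO_a$, and $\bar u\to+\infty$ on $\cC_a$. We have $(1+|D\bar u|^2)^{-1/2}=\sin\vartheta(d)$, which is at least $cd$ for $d\le4$. Hence, for large $a$ and $d\le4$,
$$\dv\frac{D\bar u}{\sqrt{1+|D\bar u|^2}}=\vartheta'\sin\vartheta-\cos\vartheta\,\Delta d\le\frac12\sin\vartheta+\frac{C(n)\,d}{a^2}<\sin\vartheta.$$
Elsewhere $\bar u=0$. So $\bar u$ is a strict supersolution of \eqref{eq} in $\cO_a$. We fix such an $a$.

{\bf Step 2.} {\it Approximate solutions.} For large $k$, round off the two convex edges of $\cO_a\cap\{r<k+1\}$. This gives a smooth, bounded, invariant domain $\omega_k\subset\cO_a$, which agrees with $\cO_a$ in $\{r<k\}$ and whose boundary has nonnegative mean curvature. Indeed, along the upper profile $x_1=f(r)$, the curvature condition means that $r^{n-2}f'/\sqrt{1+(f')^2}$ is nonincreasing. This quantity is constant on the catenoid, and it suffices to let it decrease quickly near $r=k+1$.

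Choose smooth invariant boundary data $0\le\psi_k\le k$, equal to $k$ for $r\le k-1$ and to $0$ for $r\ge k$. The Dirichlet problem for \eqref{eq} on a smooth bounded domain with nonnegative boundary mean curvature has a unique smooth solution (see \cite{Ser} and \cite[Chapters 14, 15]{GT}; constants and the bowl give the height bounds). Let $u_k$ be the solution on $\omega_k$ with data $\psi_k$. It is invariant, and Step 1 and the maximum principle give
\begin{equation}\label{upper}
u_k\le\bar u\quad\text{in }\omega_k.
\end{equation}

{\bf Step 3.} {\it Limits are never vertical.} Let $t_k$ be a sequence bounded from above, and let $\Sigma_k$ be the graph of $u_k-t_k$. The boundaries of the $\Sigma_k$ leave every compact set. For a fixed ball $B$ and large $k$, the divergence theorem and \eqref{calib}, applied on the part of the epigraph inside $B$, give
$$\cH^n(\Sigma_k\cap B)\le|B|+\cH^n(\partial B).$$
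Moreover $\Sigma_k$ is minimal for the metric $e^{2z/n}|dX|^2$ (see \cite{Ilm}), and it is stable because $\nu\cdot e$ is a positive Jacobi field.

By the compactness theorem of \cite{SS}, a subsequence converges to a closed set that is an embedded translator outside a singular set of dimension at most $n-7$. Away from that set the convergence is smooth, possibly with multiplicity. The singular set is invariant and lies in $\{r\ge a\}$, where the orbits have dimension $n-2$. Hence it is empty.

Let $\Gamma$ be a component of the limit that meets $\cO_a\times\R$. Since $\cC_a\times\R$ is a translator, the strong maximum principle gives
\begin{equation}\label{inside}
\Gamma\subset\cO_a\times\R.
\end{equation}
We claim that $\nu\cdot e$ does not vanish on $\Gamma$. Locally it does not change sign, because $\Gamma$ is a limit of graphs. So by \eqref{id2} its zero set is open and closed. If this set is nonempty, then $\Gamma=M\times\R$, where $M\subset\cO_a$ is a complete invariant minimal hypersurface. Thus $M$ is a hyperplane $\{x_1={\rm const}\}$, or a translate along the axis of some catenoid $\cC_{a'}$. The hyperplane meets the axis, so it is not contained in $\cO_a$. For the catenoid, the position of the neck forces $a'>a$. But then $a'\gamma(r/a')>a\gamma(r/a)$ for large $r$, so its two ends cannot both lie in $\cO_a$. This proves the claim.

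{\bf Step 4.} {\it Conclusion.} Suppose that $x_k\to x_*\in\cO_a$ and $|Du_k(x_k)|\to\infty$ along a subsequence. By \eqref{upper}, we may take $t_k=u_k(x_k)$ in Step 3. The limit then has $\nu\cdot e=0$ at $(x_*,0)$, contrary to the claim. So $Du_k$ is locally bounded in $\cO_a$, uniformly in $k$.

Fix $x_0\in\cO_a$. A subsequence of $u_k-u_k(x_0)$ converges locally smoothly to an invariant solution $u$ on $\cO_a$. Apply Step 3 with $t_k=u_k(x_0)$. By \eqref{inside}, the component of the limit through $(x_0,0)$ is exactly the graph of $u$. This graph is therefore closed, hence complete.

Finally, consider $u$ on the ray $\{x_1=0,\ r>a\}$, where $|u|\to\infty$ as $r\to a$. If $u\to-\infty$, then $u_{rr}<0$ somewhere. If $u\to+\infty$, then $u_r<0$ somewhere, and $u_r/r$ is an eigenvalue of $D^2u$. In both cases $D^2u$ has a negative eigenvalue at some point.\qed

\end{document}
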